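\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\E}{\mathrm e}
\newcommand{\D}{\mathrm d}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\X}{\mathsf X}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sch}{\mathcal S}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
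\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{\textbf{Index theorems for representations of Lie groups\\ and for Shubin calculi}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Fredholm index of pseudodifferential operators acting in a unitary representation of a Lie group. The group is arbitrary, and the representation only needs to have a distribution character. Ellipticity is required only on the wave front set of the representation, which is in general a singular cone. The index is the value of the character on an explicit expression in the principal symbol. If the character is given by Kirillov's formula or by one of Rossmann's contour integrals, this becomes a formula of Atiyah--Singer type on the coadjoint orbit.

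We also solve the index problem for the Shubin calculi on graded Lie groups of Ewert and Schmitt, whose principal symbols are operator valued. Both results use the centre of mass in a Lie group.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $P$ be an elliptic square system in the Shubin calculus on $\RR^n$, with principal symbol $p$. By the theorem of Fedosov \cite{Fed70} and H\"ormander \cite[Section~19.3]{Hor85},
\begin{equation}\label{eq:FH}
\ind P=-\frac{(n-1)!}{(2\pi\I)^n(2n-1)!}\int_{S^{2n-1}}\tr(p^{-1}\D p)^{2n-1},
\end{equation}
where $T^*\RR^n$ is oriented by $(\sum\D\xi_i\wedge\D x_i)^n$. The differential operators in this calculus form the image of the enveloping algebra of the Heisenberg group in the Schr\"odinger representation, and $T^*\RR^n$ is the coadjoint orbit of that representation. So \eqref{eq:FH} is a statement about one representation of one Lie group.

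\paragraph{Shubin calculi on graded groups}
Ewert and Schmitt \cite{ES24} construct Shubin calculi for actions of graded Lie groups. Their examples include the harmonic oscillator on the Heisenberg group, which is again the image of an element of an enveloping algebra in an irreducible representation. They prove that elliptic operators are Fredholm and leave the computation of the index open.

\paragraph{Objectives}
We answer two questions.
\begin{enumerate}
\item[(Q1)] Let $\pi$ be a unitary representation of a Lie group $G$, and let $P$ be a matrix of invariant (pseudo)differential operators on $G$ whose principal symbol is invertible on the wave front set of $\pi$. What is the index of $\pi(P)$?
\item[(Q2)] What is the index of an elliptic operator in the calculi of \cite{ES24}?
\end{enumerate}
In (Q1) the symbol is a matrix function, but no manifold is given on which $\pi(P)$ is pseudodifferential. The wave front set takes the place of the cotangent bundle. For a semisimple group it is a union of nilpotent orbits. In (Q2) the operators act on a vector space, but their symbols are convolution operators on a nilpotent group.

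\paragraph{Index and character}
Suppose that $\pi$ has a distribution character $\Theta$. Let $\ch(p)$ be a Chern character form of the principal symbol on $\g^*$, and let $\Pi$ be the Lie--Poisson bivector. Our main result, Theorem~\ref{thm:main}, states that $\pi(P)$ is Fredholm on the smooth vectors and that
\begin{equation}\label{eq:intro-main}
\ind\pi(P)=\Theta\Bigl(\mathcal F^{-1}\sum_{l\ge0}\frac{(-\I)^l}{l!}\,\iota_\Pi^l\ch(p)_{[2l]}\Bigr).
\end{equation}
Here $\mathcal F$ is the Euclidean Fourier transform. The form $\ch(p)$ is taken in a representative whose inverse Fourier transform is supported near $0\in\g$. There is no assumption on $G$, and $\pi$ need not be irreducible.

\paragraph{Index and coadjoint orbits}
If Kirillov's character formula holds for $\pi$ with an orbit $(\OO,\omega)$ of dimension $2n$, then \eqref{eq:intro-main} becomes, for almost all large $R$,
\begin{equation}\label{eq:intro-orbit}
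\ind\pi(P)=-\sum_{l=1}^n\frac{(l-1)!}{(2\pi\I)^l(2l-1)!}\int_{\OO\cap\{|\xi|=R\}}\tr(p^{-1}\D p)^{2l-1}\wedge\frac{(\omega/2\pi)^{n-l}}{(n-l)!}.
\end{equation}
Theorem~\ref{thm:orbit} proves this also for contours in complex orbits. It covers all irreducible unitary representations of simply connected nilpotent groups, where only the term $l=n$ remains. It also covers all irreducible unitary representations with regular infinitesimal character of connected linear semisimple groups. As an application, we express Euler characteristics of Lie algebra cohomology as symplectic volumes.

\paragraph{Index in the Shubin calculi}
The principal cosymbol of an elliptic operator in \cite{ES24} is a distribution on a graded group $H$ of dimension $2n$. Together with an inverse modulo Schwartz functions, it determines an explicit matrix $f$ of Schwartz functions on $H$. Theorem~\ref{thm:shubin} shows that the index is
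\[
(-2\pi\I)^n\frac{(2n)!}{n!}\int_{h_0\cdots h_{2n}=1}\tr\bigl(f(h_0)\cdots f(h_{2n})\bigr)\Vol(1,h_1,h_1h_2,\dots,h_1\cdots h_{2n}).
\]
The polynomial $\Vol$ is the volume of a simplex in $H$ and can be computed from the Baker--Campbell--Hausdorff formula. Theorem~\ref{thm:main} uses the ordinary order of operators and Theorem~\ref{thm:shubin} the graded order, so neither contains the other.

\paragraph{Method and earlier work}
The main new tool is an explicit chain map from the cyclic complex of distributions near the unit of $G$ to the de Rham complex of $\g^*$. It is built from the centre of mass of a loop in $G$. It converts the trace formula for the index into the pairing of a closed current with a closed form, with no error term. A scaling argument then replaces this form by $\ch(p)$.

Wave front sets of representations are due to Howe \cite{How81}, and symbol calculi in representations were developed in \cite{Man95,NV21}. Kassel \cite{Kas88} computed the cyclic homology of enveloping algebras in terms of forms on $\g^*$. The shape of \eqref{eq:intro-main} is that of the algebraic index theorem for formal deformations of Poisson manifolds \cite{TT01,DR09}, which we do not use. The analytic formulas known to us require a model of $\pi$ on which the operators are pseudodifferential or Toeplitz \cite{BdM79}. We borrow the centre of mass from Grove and Karcher \cite{GK73}, the exponential of the equivariant symplectic form from Berline and Vergne \cite{BGV92}, and the relation between Connes' operator $B$ and the rotation of loops from \cite{GJP91}.

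For (Q2) we follow the deformation method of \cite{Con94,ENN96} and use group cocycles as in \cite{CM90,PPT15}. Index theorems for Rockland operators on compact manifolds, which also rest on the Connes--Thom isomorphism, are found in \cite{BvE14,Moh22,GK22}.

\paragraph{Outline}
Section~\ref{sec:operators} collects the analytic tools. Section~\ref{sec:chern} constructs the chain map. Sections~\ref{sec:index} and~\ref{sec:shubin} answer (Q1) and (Q2). Section~\ref{sec:examples} contains applications and compares our formulas with known ones.

\paragraph{Notation}
We put $N=\dim G$, fix a Euclidean norm on $\g$ and write $\g_\varepsilon$ for the open ball of radius $\varepsilon$. Small balls are identified with neighbourhoods of the unit by $\exp$. The dual $\mathcal E'(G)$ of $C^\infty(G)$ is a unital convolution algebra. We use the Fourier transform
\[
\mathcal Fu(\xi)=\widehat u(\xi)=\langle u,\E^{\I\langle\xi,\cdot\rangle}\rangle .
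\]
The space $\OO_M(\g^*)$ consists of the smooth functions each of whose derivatives is polynomially bounded. Cones are subsets of $\g^*\setminus\{0\}$, and their closures are taken there. For elements $P,Q$ of a unital ring we put $S_0=1-QP$, $S_1=1-PQ$ and
\begin{equation}\label{eq:idempotent}
e(P,Q)=\begin{pmatrix}S_0\\P\end{pmatrix}\begin{pmatrix}S_0&(1+S_0)Q\end{pmatrix}
=\begin{pmatrix}S_0^2&S_0(1+S_0)Q\\S_1P&1-S_1^2\end{pmatrix},\qquad
e_\infty=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\end{equation}
The row times the column is $1$, so $e(P,Q)$ is an idempotent. Every entry of $e(P,Q)-e_\infty$ has a factor $S_0$ or $S_1$.

\section{Pseudodifferential operators in representations}\label{sec:operators}

This section expresses the index through the character and a parametrix. The number of convolutions in any of our arguments is bounded in terms of $N$. Hence all supports stay as small as we wish if the initial supports are small enough.

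\subsection{Negligible distributions}

\begin{definition}
Let $U$ be an open cone. A function in $\OO_M(\g^*)$ is \emph{negligible on $U$} if it decays rapidly, with all derivatives, on every closed subcone of $U$. A distribution $u\in\mathcal E'(\g)$ is negligible on $U$ if $\widehat u$ is. A family of distributions is \emph{bounded} if the supports lie in one compact set and the Fourier transforms are bounded by one polynomial. It is \emph{uniformly negligible on $U$} if it is bounded and the decay estimates hold uniformly.
\end{definition}

\begin{lemma}\label{lem:micro}
Let $W$ be a closed subcone of an open cone $U$. There is $\delta>0$ with the following property. Let $F\colon(\g_{2\varepsilon})^l\to\CC$ and $Z\colon(\g_{2\varepsilon})^l\to\g$ be smooth, with $\|\partial Z/\partial x_i-\mathrm{id}\|\le\delta$ for all $i$. Let $u_1,\dots,u_l$ be supported in $\g_\varepsilon$, and let one of them be negligible on $U$. Then
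\[
\xi\mapsto\langle u_1\otimes\dots\otimes u_l,F\E^{\I\langle\xi,Z\rangle}\rangle
\]
decays rapidly on $W$ with all derivatives. The decay is uniform if $F,Z$ vary in bounded subsets of $C^\infty$, the $u_i$ in bounded families, and the negligible one in a uniformly negligible family.
\end{lemma}

\begin{proof}
Choose $\delta<1/4$ such that all $\eta$ with $|\eta-\xi|\le2\delta|\xi|$ for some $\xi\in W$ lie in one closed subcone of $U$. Let $\psi\in C_c^\infty((\g_{2\varepsilon})^l)$ be $1$ on $(\g_\varepsilon)^l$. Up to a constant, the function is $\int\widehat u_1(\eta_1)\cdots\widehat u_l(\eta_l)I(\xi,\eta)\,\D\eta$, where
\[
I(\xi,\eta)=\int\psi F\,\E^{\I\langle\xi,Z(x)\rangle-\I\sum\langle\eta_i,x_i\rangle}\,\D x .
\]
If $|\eta_i-\xi|\ge2\delta|\xi|$ for some $i$, the gradient of the phase is at least a constant times $|\xi|+|\eta|$. Integration by parts shows that $I$ decays rapidly in $(\xi,\eta)$ there. In the remaining region $I$ is bounded, all $|\eta_i|$ are comparable to $|\xi|$, and the negligible factor decays rapidly. Derivatives in $\xi$ only change $F$.
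\end{proof}

In particular, multiplication by a smooth function preserves uniformly negligible families.

\subsection{Parametrices}

Let $\Psi^m(G)\subset\mathcal E'(G)$ consist of all sums of a smooth compactly supported density and a distribution supported near the unit whose Fourier transform is a classical symbol of order $m\in\RR$. The leading homogeneous term of this symbol is the \emph{principal symbol}. The support of the second summand can be made arbitrarily small. Elements of degree $m$ of the enveloping algebra $\mathfrak U(\g)$ belong to $\Psi^m(G)$.

For $t\in[0,1]$ let $G_t$ be the local Lie group with product $x\cdot_ty=t^{-1}\log(\E^{tx}\E^{ty})$, where $x\cdot_0y=x+y$. Write $*_t$ for its convolution. We use the symbolic calculus for this smooth bundle of groups, see \cite[Section~18.1]{Hor85} and \cite{NWX99}. For smooth families $u_t\in\Psi^m$ and $v_t\in\Psi^{m'}$ with small supports it says the following.
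\begin{itemize}
\item The family $u_t*_tv_t$ is smooth in $\Psi^{m+m'}$, and principal symbols multiply.
\item If one factor is uniformly negligible on an open cone, so is the product.
\item Smooth families of orders $m,m-1,\dots$ can be summed asymptotically.
\end{itemize}

\begin{lemma}\label{lem:parametrix}
Let $\varepsilon$ be small and let $P\in M_r(\Psi^m(G))$ be supported in $\g_\varepsilon$. Suppose that its principal symbol $p$ is invertible on the closure of an open cone $U$. Then there is a smooth family $Q_t\in M_r(\Psi^{-m})$, supported in $\g_\varepsilon$, such that $1-Q_t*_tP$ and $1-P*_tQ_t$ are uniformly negligible on $U$.
\end{lemma}

\begin{proof}
Choose $Q'$ whose principal symbol equals $p^{-1}$ on $U$. Then $Q'*_tP=1-R_t-R'$, where $R_t$ has order $-1$ and $R'$ is negligible on $U$. An asymptotic sum of the terms $R_t^l*_tQ'$, $l\ge0$, is a left inverse of $P$ modulo negligible families. A right inverse is obtained in the same way, and so the two agree modulo negligible families. Cutting off to $\g_\varepsilon$ changes them by a smooth family of smooth densities.
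\end{proof}

\subsection{Characters and the Fredholm property}

Let $\pi$ be a unitary representation of $G$ on $\HH$. The algebra $\mathcal E'(G)$ acts on the smooth vectors $\HH^\infty$. We assume throughout that $\pi$ is of \emph{trace class}, which means that $\pi(u)$ is of trace class for each smooth compactly supported density $u$. The \emph{character} $\Theta(u)=\Tr\pi(u)$ is then continuous in $u$ and invariant under conjugation.

For $\chi_0\in C_c^\infty(\g)$ with small support put $\Theta^\vee(\xi)=\Theta(\chi_0\E^{-\I\langle\xi,x\rangle}\D x)$. The \emph{wave front set} $\WF(\pi)$ consists of the $\xi\neq0$ for which there is no $\chi_0$ with $\chi_0(0)\neq0$ such that $\Theta^\vee$ decays rapidly on a conic neighbourhood of $\xi$. This is the wave front set of $\Theta$ at the unit, compare \cite{How81}.

\begin{definition}
An element $P\in M_r(\Psi^m(G))$ is \emph{$\pi$-elliptic} if its principal symbol $p$ is invertible on $\WF(\pi)$.
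\end{definition}

For such a $P$, fix open cones $V,U$ with
\begin{equation}\label{eq:cones}
\WF(\pi)\subset V,\qquad\overline V\subset U,\qquad p\text{ invertible on }\overline U .
\end{equation}
Choose $\varepsilon_0>0$ and $\chi_0$, equal to $1$ on $\g_{\varepsilon_0}$, such that $\Theta^\vee$ decays rapidly outside a closed subcone of $V$. The formula
\begin{equation}\label{eq:extension}
\Theta(u)=(2\pi)^{-N}\int\widehat u(\xi)\Theta^\vee(\xi)\,\D\xi
\end{equation}
extends $\Theta$ to all $u\in\mathcal E'(\g_{\varepsilon_0})$ that are negligible on $V$. On a uniformly negligible family, this extension is bounded. By dominated convergence it is also continuous there under pointwise convergence of $\widehat u$.

We need the following form of Calder\'on's formula.

\begin{lemma}\label{lem:calderon}
Let $E$ be a dense subspace of a Hilbert space and let $P,Q\colon E\to E$ be linear. Suppose that $S_0=1-QP$ and $S_1=1-PQ$ extend to Hilbert--Schmidt operators with range in $E$. Then $P$ and $Q$ have finite dimensional kernel and cokernel, and
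\[
\ind P=-\ind Q=\Tr S_0^2-\Tr S_1^2 .
\]
\end{lemma}

\begin{proof}
For $z\ne0$ the generalized eigenspace $E_i(z)$ of $S_i$ is finite dimensional and lies in $E$. Note that $(1-S_i)v\in E$ implies $v\in E$. So the Riesz decomposition restricts to $E=E_i(1)\oplus F_i$, where $F_i=(1-S_i)^LE$ for large $L$, and $1-S_i$ is bijective on $F_i$. The maps $P$ and $Q$ intertwine $S_0$ and $S_1$. They are therefore bijections between $F_0$ and $F_1$, and between $E_0(z)$ and $E_1(z)$ for $z\neq0,1$. Hence $\ind P=-\ind Q=\dim E_0(1)-\dim E_1(1)$. By Lidskii's theorem this number is $\Tr S_0^2-\Tr S_1^2$.
\end{proof}

\begin{proposition}\label{prop:fredholm}
There is $\varepsilon>0$ with the following property. Let $P\in M_r(\Psi^m(G))$ and $Q\in M_r(\Psi^{-m}(G))$ be supported in $\g_\varepsilon$, with $S_0$ and $S_1$ negligible on $U$. Then $\pi(P)$ has finite dimensional kernel and cokernel on $(\HH^\infty)^r$, and
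\[
\ind\pi(P)=\Theta\bigl(\tr(e(P,Q)-e_\infty)\bigr).
\]
Adding a matrix of smooth compactly supported densities to $P$ does not change the index.
\end{proposition}

\begin{proof}
Let $R$ be an entry of $D*S_i$ with $D\in\mathfrak U(\g)$. It is negligible on $U$. Let $\phi_\nu$ be smooth probability densities whose supports shrink to the unit. Apply Lemma~\ref{lem:micro} with $W=\overline V$ and with the group product as $Z$. It shows that $\phi_\nu^**R^**R*\phi_\nu$ is uniformly negligible on $V$. Hence
\[
\|\pi(R)\pi(\phi_\nu)\|_{\mathrm{HS}}^2=\Theta(\phi_\nu^**R^**R*\phi_\nu)
\]
is bounded, and $\pi(R)$ extends to a Hilbert--Schmidt operator. Since $D$ is arbitrary, $\pi(S_i)$ has range in $(\HH^\infty)^r$. So Lemma~\ref{lem:calderon} applies. Moreover,
\[
\Tr\pi(S_i)^2=\lim_\nu\Tr\bigl(\pi(S_i)^2\pi(\phi_\nu)\bigr)=\lim_\nu\Theta(\tr S_i^2*\phi_\nu)=\Theta(\tr S_i^2),
\]
again by Lemma~\ref{lem:micro}. A smooth perturbation of $P$ changes $S_i$ by smooth densities. Lemma~\ref{lem:calderon} still applies, and the index remains $-\ind\pi(Q)$.
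\end{proof}

\section{A Chern character for convolution algebras}\label{sec:chern}

In this section, we assign a closed form on $\g^*$ to each idempotent supported near the unit, and a closed current to $\pi$. We fix a smooth $\Ad$-invariant function $j$ near $0\in\g$ with $j(0)=1$, and take $\varepsilon_0$ so small that $j$ is defined and has no zeros on $\g_{\varepsilon_0}$. The choice $j=1$ gives \eqref{eq:intro-main}. Other choices are needed for Kirillov's formula.

\subsection{Centres of mass}

Let $y\colon\RR/\ZZ\to G$ be a piecewise continuous loop with values close to the unit. The map $c\mapsto\int_0^1\log(c^{-1}y(\sigma))\,\D\sigma$ is $C^1$-close to $c\mapsto-\log c$. So it has a unique zero near the unit, the \emph{centre of mass} of $y$. Rotating $y$ does not change this point, and a small left translation of $y$ translates it in the same way.

Let $g_i=\E^{x_i}$, $0\le i\le k$, be close to the unit, and write $g_0\cdots g_k=\E^Y$. Put
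\[
\widetilde\Delta^k=\{s\in\RR^{k+1}\mid s_0\le\dots\le s_k\le s_0+1,\ |s_0|\le1\},\qquad s_{k+1}=s_0+1 .
\]
For $s\in\widetilde\Delta^k$ define a step function $\gamma\colon\RR\to G$ by
\[
\gamma(\sigma)=\E^{lY}g_0\cdots g_i\qquad\text{for }s_i+l\le\sigma<s_{i+1}+l,\quad l\in\ZZ .
\]
It jumps by right multiplication with $g_i$ at the points of $s_i+\ZZ$. The function $\E^{-\sigma Y}\gamma(\sigma)$ is periodic. Its centre of mass $c$ depends smoothly on $(g,s)$ by the implicit function theorem. We treat the $g_i$ as parameters, so $\D$ acts only on $s$ and on $\xi\in\g^*$.

\begin{definition}
Put $X=\Ad(c^{-1})Y$ and $\mu=c^{-1}\D c$. Define an even form on $\g^*\times\widetilde\Delta^k$ by
\[
\Xi=j(X)^{-1}\exp\bigl(\I\langle\xi,X\rangle-\I\,\D\langle\xi,\mu\rangle\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:Xi}
Let $T=\sum_{i=0}^k\partial/\partial s_i$.
\begin{enumerate}
\item A constant left translation of $\gamma$ does not change $X$ and $\mu$. So they depend only on the positions and values of the jumps.
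\item The form $\Xi$ is invariant under $T$, and $\D\Xi=-\iota_T\Xi$.
\item For $k=0$ one has $X=x_0$.
\item One has $X=\sum x_i+O(|x|^2)$ and $\mu=-\sum x_i\,\D s_i+O(|x|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $\gamma$ by $h\gamma$ replaces $Y$ by $\Ad(h)Y$ and $c$ by $hc$. This gives (1).

The flow of $T$ at time $a$ replaces $\gamma(\sigma)$ by $\gamma(\sigma-a)$, and hence $c$ by $\E^{-aY}c$. So $X$ and $\mu$ are invariant, and $\iota_T\mu=-X$. Cartan's formula gives $\iota_T\D\langle\xi,\mu\rangle=\D\langle\xi,X\rangle$. Thus $\D+\iota_T$ annihilates the exponent. As $j(X)=j(Y)$ does not depend on $s$, (2) follows.

For $k=0$ the loop and its centre of mass lie in $\exp(\RR Y)$, which gives (3). For (4), note that $\log c=\int_0^1(\log\gamma(\sigma)-\sigma Y)\,\D\sigma+O(|x|^2)$. The part of this expression that is linear in $x$ has derivative $-x_i$ with respect to $s_i$.
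\end{proof}

\subsection{The chain map}

We use normalized chains $u_0\otimes\dots\otimes u_k$ over $\mathcal E'(G)$, so a chain is zero if some $u_i$ with $i\ge1$ is a scalar. The differentials are
\begin{align*}
b(u_0\otimes\dots\otimes u_k)&=\sum_{i=0}^{k-1}(-1)^iu_0\otimes\dots\otimes u_i*u_{i+1}\otimes\dots\otimes u_k+(-1)^ku_k*u_0\otimes\dots\otimes u_{k-1},\\
B(u_0\otimes\dots\otimes u_k)&=\sum_{i=0}^k(-1)^{ki}\,1\otimes u_i\otimes\dots\otimes u_k\otimes u_0\otimes\dots\otimes u_{i-1}.
\end{align*}
Let $\Delta^k=\{s\in\widetilde\Delta^k\mid s_0=0\}$, oriented by $\D s_k\wedge\dots\wedge\D s_1$. When integrating over $\Delta^k$ we write the $\D s_i$ to the right of the $\D\xi_a$. For a chain $z$ of degree $k$ with small support define
\[
\Phi(z)=\Bigl\langle z,\int_{\Delta^k}\Xi\Bigr\rangle ,
\]
where $z$ acts as a distribution in $(g_0,\dots,g_k)$. This is a form of mixed degree on $\g^*$. If $g_i=1$, then $c$ does not depend on $s_i$, so $\Phi$ is well defined on normalized chains. The $\D s_i$ enter $\Xi$ only through the $N$ components of $\mu$, because $\D\mu=-\frac12[\mu,\mu]$. Hence $\Phi$ vanishes for $k>N$.

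Let $(E_a)$ be a basis of $\g$. Put $\xi_a=\langle\xi,E_a\rangle$ and $\Pi_{ab}=\langle\xi,[E_a,E_b]\rangle$, and let $\iota^a$ be the contraction with $\partial/\partial\xi_a$. Define
\[
\iota_\Pi=\frac12\sum_{a,b}\Pi_{ab}\,\iota^b\iota^a,\qquad
\Lambda\eta=\bigl(\E^{-\I\iota_\Pi}\eta\bigr)_{[0]}=\sum_l\frac{(-\I)^l}{l!}\iota_\Pi^l\eta_{[2l]},
\]
where $\eta_{[l]}$ is the part of degree $l$ in the $\D\xi_a$. Thus $\iota_\Pi(\D\xi_a\wedge\D\xi_b)=\Pi_{ab}$.

\begin{proposition}\label{prop:chain}
Let $z$ be a chain of degree $k$ with small support.
\begin{enumerate}
\item One has $\D\Phi(z)=\Phi(bz)+\Phi(Bz)$.
\item One has $\Lambda\Phi(z)=0$ for $k\ge1$, and $\Lambda\Phi(z)=\mathcal F(j^{-1}z)$ for $k=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\partial_i$ be the face $s_i=s_{i+1}$ of $\Delta^k$. Two jumps merge there. By Lemma~\ref{lem:Xi}(1), $\Xi$ restricts to the form of $(g_0,\dots,g_ig_{i+1},\dots,g_k)$ for $i<k$, and to that of $(g_kg_0,g_1,\dots,g_{k-1})$ for $i=k$. With our orientations, $\partial\Delta^k=\sum(-1)^{k-i}\partial_i$. Since $\Xi$ is even, its part of degree $k-1$ in $\D s$ has parity $k-1$ in $\D\xi$. Stokes' theorem therefore gives
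\begin{equation}\label{eq:stokes}
\Bigl\langle z,\int_{\Delta^k}\D\Xi\Bigr\rangle=\D\Phi(z)-\Phi(bz).
\end{equation}

Next let $K=\{s\in\widetilde\Delta^k\mid0\le s_0\le1\}$, oriented by $\D s_k\wedge\dots\wedge\D s_0$. It is the union of the simplices $K_i=\{s_{i-1}\le1\le s_i\}$ for $1\le i\le k+1$. The coordinates
\[
(s_i-1,\dots,s_k-1,s_0,\dots,s_{i-1})
\]
identify $K_i$ with $\Delta^{k+1}$ and change the orientation by $(-1)^{ki}$. By Lemma~\ref{lem:Xi}(1) they turn $\Xi$ into the form of $(1,g_i,\dots,g_k,g_0,\dots,g_{i-1})$. Hence $\Phi(Bz)=\langle z,\int_K\Xi\rangle$.

In the coordinates $(s_1-s_0,\dots,s_k-s_0,s_0)$ we have $K=\Delta^k\times[0,1]$ and $T=\partial/\partial s_0$. As $\Xi$ is even and invariant under $T$,
\[
\int_K\Xi=-\int_{\Delta^k}\iota_T\Xi=\int_{\Delta^k}\D\Xi .
\]
Together with \eqref{eq:stokes}, this proves (1).

(2) Put $w=\frac12\sum\Pi_{ab}\,\mu^a\wedge\mu^b$. The Maurer--Cartan equation gives
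\[
\Xi=j(X)^{-1}\E^{\I\langle\xi,X\rangle}\,\E^{\I w}\exp\Bigl(-\I\sum_a\D\xi_a\wedge\mu^a\Bigr).
\]
So $\iota^a\Xi=-\I\mu^a\wedge\Xi$ and $\iota^b\iota^a\Xi=\mu^a\wedge\mu^b\wedge\Xi$, that is, $\iota_\Pi\Xi=w\wedge\Xi$. The operator $\E^{-\I\iota_\Pi}$ thus removes the factor $\E^{\I w}$, and $\Lambda\Xi=j(X)^{-1}\E^{\I\langle\xi,X\rangle}$. This contains no $\D s_i$, so its integral over $\Delta^k$ vanishes for $k\ge1$. For $k=0$ use Lemma~\ref{lem:Xi}(3).
\end{proof}

For an idempotent matrix $e$ over a unital algebra, the series
\begin{equation}\label{eq:cyclic}
z(e)=\tr e+\sum_{l\ge1}(-1)^l\frac{(2l)!}{l!}\tr\bigl((e-\tfrac12)\otimes e^{\otimes2l}\bigr)
\end{equation}
satisfies $(b+B)z(e)=0$, see \cite{GS89}. We obtain the following.

\begin{corollary}\label{cor:Ch}
Let $e\in M_{2r}(\mathcal E'(G))$ be an idempotent with small support. Then $\Ch(e)=\Phi(z(e))-r$ is closed, and
\[
j\cdot\mathcal F^{-1}\Lambda\Ch(e)=\tr(e-e_\infty).
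\]
\end{corollary}

\subsection{The current of a representation}

Let $\Omega_V$ be the complex of forms on $\g^*$ whose coefficients lie in $\OO_M(\g^*)$ and are negligible on $V$. Fix $\chi\in C_c^\infty(\g_{\varepsilon_0})$ equal to $1$ near $0$. For $\eta\in\Omega_V$, let $\eta^\chi$ be obtained by applying $\mathcal F\chi\mathcal F^{-1}$ to each coefficient. This operation is convolution with a Schwartz function of integral $1$, so it preserves $\Omega_V$ and commutes with $\D$.

\begin{definition}
The \emph{current of $\pi$} is the functional on $\Omega_V$ given by
\[
[\pi](\eta)=\Theta\bigl(j\cdot\mathcal F^{-1}\Lambda(\eta^\chi)\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:current}
Let $\rho_t(\xi)=t\xi$ for $t>0$.
\begin{enumerate}
\item The functional $[\pi]$ vanishes on $\D\Omega_V$.
\item If $\eta\in\Omega_V$ is closed, then $\rho_t^*\eta-\eta$ and $\eta^\chi-\eta$ lie in $\D\Omega_V$.
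\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Jacobi identity implies $[\iota_\Pi,[\iota_\Pi,\D]]=0$, see \cite{Kos85}. Hence $\E^{-\I\iota_\Pi}\D=(\D-\I[\iota_\Pi,\D])\E^{-\I\iota_\Pi}$. Write the degree one part of $\E^{-\I\iota_\Pi}\eta^\chi$ as $\sum\widehat u_a\,\D\xi_a$. Then
\[
\Lambda\D\eta^\chi=-\I\sum_a\iota_\Pi(\D\widehat u_a\wedge\D\xi_a)=\I\sum_a\frac{\D}{\D\sigma}\Big|_{\sigma=0}\mathcal F\bigl(\Ad(\E^{\sigma E_a})_*u_a\bigr).
\]
The functional $u\mapsto\Theta(ju)$ is $\Ad$-invariant, so it annihilates these derivatives if the $u_a$ are smooth. The general case follows by Euclidean mollification and the continuity of \eqref{eq:extension}.

(2) Let $\mathsf E$ be the Euler vector field and let $\tau_\zeta$ be the translation by $\zeta\in\g^*$. Then
\[
\rho_t^*\eta-\eta=\D\int_1^t\rho_\sigma^*\iota_{\mathsf E}\eta\,\frac{\D\sigma}\sigma,\qquad
\tau_\zeta^*\eta-\eta=\D\int_0^1\tau_{\sigma\zeta}^*\iota_\zeta\eta\,\D\sigma .
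\]
Both primitives lie in $\Omega_V$. Each estimate for the second one grows at most polynomially in $\zeta$, so we may integrate it against a Schwartz function of $\zeta$.
\end{proof}

\section{The index theorem for representations}\label{sec:index}

We now combine the two previous sections. Throughout, $P$ is $\pi$-elliptic and the cones are as in \eqref{eq:cones}.

\subsection{The index in terms of the character}

Choose a classical symbol $a$ with principal part $p$. Choose $a'\in M_r(\OO_M(\g^*))$ such that $1-aa'$ and $1-a'a$ are negligible on $V$. For example, take $a'=\psi a^{-1}$ with a cut-off symbol $\psi$ that equals $1$ on $V$ outside a ball. Form $e=e(a,a')$ with the pointwise product and put
\[
\ch(p)=\tr\bigl(e\exp(-\D e\wedge\D e)\bigr)-r\in\Omega_V .
\]
This form is closed, and its class modulo $\D\Omega_V$ depends only on $p$. Indeed, the possible $a'$ for a given $a$ form a convex set, and along a segment $a_\sigma$ we can take $a_\sigma'=\psi a_\sigma^{-1}$. So any two choices are joined by a piecewise smooth path. Each term of the Chern--Weil transgression form contains the negligible factor $\partial_\sigma e$.

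\begin{theorem}\label{thm:main}
Let $G$ be a Lie group and let $\pi$ be a unitary representation of trace class. Let $P\in M_r(\Psi^m(G))$ have a principal symbol $p$ that is invertible on $\WF(\pi)$. Then $\pi(P)$ has finite dimensional kernel and cokernel on $(\HH^\infty)^r$, and
\[
\ind\pi(P)=[\pi]\bigl(\ch(p)\bigr)=\Theta\bigl(j\cdot\mathcal F^{-1}\Lambda(\ch(p)^\chi)\bigr)
\]
for all choices of $j$ and $\chi$ as in Section~\ref{sec:chern}.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:parametrix} and Proposition~\ref{prop:fredholm}, the index is finite and we may assume that $P$ is supported in $\g_\varepsilon$, with $\varepsilon$ as small as we wish. Let $Q_t$ be as in Lemma~\ref{lem:parametrix}, and form $e_t=e(P,Q_t)$ with the product $*_t$. The family $e_t-e_\infty$ is uniformly negligible on $U$.

For $t>0$ the map $x\mapsto tx$ is a local isomorphism $G_t\to G$. Denote the push-forward under it by $u\mapsto u^{(t)}$. Proposition~\ref{prop:fredholm} and Corollary~\ref{cor:Ch} give
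\begin{equation}\label{eq:exact}
\ind\pi(P^{(t)})=\Theta\bigl(j\cdot\mathcal F^{-1}\Lambda\Ch(e_t^{(t)})\bigr).
\end{equation}

\textbf{(1)} We rescale the form on the right. Put $X_t(x,s)=t^{-1}X(tx,s)$ and $\mu_t(x,s)=t^{-1}\mu(tx,s)$. By Lemma~\ref{lem:Xi}(4), both extend smoothly to $t=0$, and so does
\[
\Xi_t=j(tX_t)^{-1}\exp\bigl(\I\langle\xi,X_t\rangle-\I\,\D\langle\xi,\mu_t\rangle\bigr).
\]
Define $\eta_t$ for $t\in[0,1]$ by the formula for $\Ch$, with $e_t$ and $\Xi_t$ in place of $e$ and $\Xi$. For $t>0$ we have $\Ch(e_t^{(t)})=\rho_t^*\eta_t$, so $\eta_t$ is closed.

\textbf{(2)} We estimate $\eta_t$. Since chains are normalized, we may replace $e_t^{\otimes2l}$ by $(e_t-e_\infty)^{\otimes2l}$ in \eqref{eq:cyclic}. Also $\tr e_t-r=\tr(e_t-e_\infty)$. So each coefficient of $\eta_t$ is a finite sum of polynomials in $\xi$ times expressions
\[
\int_{\Delta^k}\langle u_0\otimes\dots\otimes u_k,F\E^{\I\langle\xi,X_t\rangle}\rangle\,\D s,\qquad k\le N .
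\]
Here $F$ is smooth in $(x,s,t)$, the $u_i$ form bounded families, and $u_k$ is uniformly negligible on $U$. Moreover, $\partial X_t/\partial x_i=\mathrm{id}+O(|x|)$ uniformly in $s$ and $t$. For small $\varepsilon$, Lemma~\ref{lem:micro} shows that the coefficients of $\mathcal F^{-1}\eta_t$ are uniformly negligible on $V$. Their supports lie in the image of $X_t$, hence in a ball on which $\chi=1$. Thus $\eta_t^\chi=\eta_t$ and $(\rho_t^*\eta_t)^\chi=\rho_t^*\eta_t$. As $\eta_t(\xi)$ is continuous in $t$, the function $t\mapsto[\pi](\eta_t)$ is continuous on $[0,1]$.

\textbf{(3)} By \eqref{eq:exact} and Lemma~\ref{lem:current},
\[
\ind\pi(P^{(t)})=[\pi](\rho_t^*\eta_t)=[\pi](\eta_t)\qquad\text{for }0<t\le1 .
\]
The left side is an integer, so the right side is constant on $[0,1]$. Hence $\ind\pi(P)=[\pi](\eta_0)$. Finally,
\[
\Xi_0|_{\Delta^k}=\E^{\I\langle\xi,x_0+\dots+x_k\rangle}\prod_{i=1}^k\bigl(1+\I\langle\D\xi,x_i\rangle\wedge\D s_i\bigr).
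\]
So at $t=0$ the chain $u_0\otimes\dots\otimes u_k$ is mapped to $\frac1{k!}\widehat u_0\,\D\widehat u_1\wedge\dots\wedge\D\widehat u_k$. Apply this to \eqref{eq:cyclic} with $\widehat e_0=e(\widehat P,\widehat Q_0)$, and use $\tr(\D\widehat e_0)^{2l}=0$ for $l\ge1$. We find that $\eta_0$ is the form $\ch(p)$ for the choice $a=\widehat P$, $a'=\widehat Q_0$.
\end{proof}

\subsection{The index as an integral over an orbit}

A real or complex coadjoint orbit carries the symplectic form $\omega_\xi(\ad^*_x\xi,\ad^*_y\xi)=\langle\xi,[x,y]\rangle$.

\begin{definition}\label{def:cycle}
A \emph{Kirillov cycle} for $\pi$ is a locally finite, piecewise smooth $2n$-cycle $\Gamma$ in a coadjoint orbit of complex dimension $2n$ in $\g_\CC^*$, with the following properties.
\begin{enumerate}
\item The support of $\Gamma$ is closed in $\g_\CC^*$ and has bounded imaginary part.
\item The volume of $\Gamma$ in balls and the norm of $\omega$ along $\Gamma$ grow at most polynomially.
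\item For some $j$ as in Section~\ref{sec:chern} and all smooth densities $u$ supported near $0$,
\begin{equation}\label{eq:kirillov}
\Theta(ju)=\frac1{(2\pi)^nn!}\int_\Gamma\widehat u\,\omega^n .
\end{equation}
\end{enumerate}
Its \emph{asymptotic cone} $C$ is the set of nonzero limits of sequences $t_\nu\re\xi_\nu$ with $\xi_\nu$ in the support of $\Gamma$ and $t_\nu\downarrow0$.
\end{definition}

\begin{example}\label{ex:cycles}
Formula \eqref{eq:kirillov} is known in the following cases, with $j(x)=\det^{1/2}\bigl(\sinh(\ad x/2)/(\ad x/2)\bigr)$.
\begin{enumerate}
\item The group is simply connected nilpotent, $\pi$ is irreducible, and $\Gamma$ is its real coadjoint orbit oriented by $\omega^n$. This is Kirillov's theorem, see \cite[Section~4.2]{CG90}.
\item The group is connected linear semisimple, $\pi$ is irreducible and tempered with regular infinitesimal character, and $\Gamma$ is a regular semisimple real orbit \cite{Ros78}.
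\item The group is connected linear semisimple and $\pi$ is any irreducible unitary representation with regular infinitesimal character. Then $\Gamma$ is a contour in the complex orbit of the infinitesimal character \cite{Ros84}. It is the image of a characteristic cycle under the twisted moment map \cite{SV98}.
\end{enumerate}
In all three cases $\Gamma$ is closed and semialgebraic, which gives the growth conditions.
\end{example}

\begin{theorem}\label{thm:orbit}
Let $\Gamma$ be a Kirillov cycle for $\pi$. Suppose that the principal symbol $p$ of $P\in M_r(\Psi^m(G))$ is invertible on $C$. Then $P$ is $\pi$-elliptic. With $V\supset C$, and with forms on $\g^*$ pulled back under $\re$, one has for almost all large $R$
\begin{align*}
\ind\pi(P)&=\frac1{(2\pi\I)^n}\int_\Gamma\ch(p)\wedge\E^{\I\omega}\\
&=-\sum_{l=1}^n\frac{(l-1)!}{(2\pi\I)^l(2l-1)!}\int_{\partial\Gamma_R}\tr(p^{-1}\D p)^{2l-1}\wedge\frac{(\omega/2\pi)^{n-l}}{(n-l)!},
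\end{align*}
where $\Gamma_R=\Gamma\cap\{|\re\xi|\le R\}$.
\end{theorem}

\begin{proof}
Take $u=\chi_0\E^{-\I\langle\xi,x\rangle}\D x$ in \eqref{eq:kirillov}. The right side decays rapidly on closed cones disjoint from $C$. Hence $\WF(\pi)\subset C$, and we can choose $V\supset C$ in \eqref{eq:cones}. Outside a bounded set, $\re\Gamma$ lies in a closed subcone of $V$.

Let $u\in\mathcal E'(\g_{\varepsilon_0})$ be negligible on $V$. For $\zeta$ in a bounded set, the distributions $\E^{-\langle\zeta,\cdot\rangle}u$ are uniformly negligible. So $\widehat u(\re\xi+\I\sigma\im\xi)$ decays rapidly on $\Gamma$, uniformly in $\sigma\in[0,1]$. By mollification, \eqref{eq:kirillov} holds for such $u$ if $\varepsilon_0$ is small.

The bivector $\Pi$ is tangent to the orbit. In a coframe with $\omega=\sum\alpha_l\wedge\beta_l$, it satisfies $\iota_\Pi(\alpha_l\wedge\beta_l)=1$ and annihilates the products of the other pairs. Checking on monomials, we see that the part of degree $2n$ of $\eta\wedge\E^{\I\omega}$ on the orbit is $\Lambda\eta\cdot(\I\omega)^n/n!$. Theorem~\ref{thm:main} now gives
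\[
\ind\pi(P)=(2\pi\I)^{-n}\int_\Gamma\ch(p)^\chi\wedge\E^{\I\omega},
\]
where $\ch(p)^\chi$ is extended holomorphically. Use the homotopy $\re\xi+\I\sigma\im\xi$ and then Lemma~\ref{lem:current}(2). They show that this form differs from the pull-back of $\ch(p)$ by the differential of a form that decays rapidly on $\Gamma$. Stokes' theorem yields the first formula.

For the second formula choose $a=p$ outside a ball, and $a'=p^{-1}$ on $V$ outside a ball. The column in \eqref{eq:idempotent} trivializes the range of $e(a,a')$. In this trivialization the Grassmann connection has the form $A=S_0\,\D S_0+(1+S_0)a'\,\D a$. Therefore $\ch(p)$ is the differential of
\[
-\int_0^1\tr\bigl(A\exp(-\sigma\,\D A-\sigma^2A^2)\bigr)\,\D\sigma .
\]
On $V$ outside a ball, $A=p^{-1}\D p$ and $\D A=-A^2$. There $\ch(p)$ vanishes, and the last expression equals $-\sum_l\frac{(l-1)!}{(2l-1)!}\tr A^{2l-1}$. Apply Stokes' theorem on $\Gamma_R$.
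\end{proof}

\section{The index theorem for Shubin calculi}\label{sec:shubin}

In this section $G$ is a graded Lie group of dimension $n$ with dilations $\alpha$, and $\X$ is a graded vector space with dilations $\beta$. The centre of mass is globally defined on nilpotent groups, and we use it to write down a cyclic cocycle that computes the index.

\subsection{The calculus}

We recall what we need from \cite[Sections~4--6]{ES24}. A \emph{Shubin action} is a polynomial right action $\theta^1$ of $G$ on $\X$ for which $\theta_v^t=\beta_t\circ\theta^1_{\alpha_t(v)}\circ\beta_{1/t}$ extends smoothly to $t=0$. We assume the two properties under which the Fredholm theory of \cite{ES24} is developed.
\begin{itemize}
\item[(P)] The map $(x,v)\mapsto(x,\theta^1_vx)$ is a polynomial diffeomorphism $\X\times G\to\X\times\X$.
\item[(R)] The maps $\theta_v^0$ are linear.
\end{itemize}
Let $\mathbf\Psi^m$ be the space of fibred distributions on the groupoid $\mathcal G=(\X\times\RR)\rtimes G$ that are homogeneous of order $m$ for the zoom action, modulo Schwartz functions. An element $\mathbb P$ restricts to $\mathbb P_t$ on each $\X\rtimes^tG$. It defines the operator $\Op(\mathbb P_1)\phi(x)=\int\mathbb P_1(x,v)\phi(\theta^1_vx)\,\D v$ on $\Sch(\X)$. The following facts hold.
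\begin{enumerate}
\item[(S1)] The Fourier transform of $\mathbb P\in\mathbf\Psi^m$ in $v$ is smooth. Outside a compact set it differs by a Schwartz function from a function that is homogeneous of degree $m$ under $(x,t,\xi)\mapsto(\beta_\lambda x,\lambda t,\alpha_\lambda\xi)$.
\item[(S2)] One has $\mathbf\Psi^m*\mathbf\Psi^{m'}\subset\mathbf\Psi^{m+m'}$. The restrictions and $\Op$ are multiplicative, and $\mathbb P_t$ is a two-sided multiplier of $\Sch(\X\rtimes^tG)$. The map $\Op$ sends Schwartz functions to operators with Schwartz kernels.
\item[(S3)] If $\mathbb P_0$ has an inverse of order $-m$ modulo Schwartz functions, so does $\mathbb P_1$. In this case $\mathbb P_1$ is called \emph{elliptic}. Then $\Op(\mathbb P_1)$ is Fredholm on the Sobolev spaces of the calculus, with the same index as on $\Sch(\X)$.
\end{enumerate}
The proof of (S3) applies to square matrices without change.

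By (R), $H=\X^*\rtimes G$ is a graded group with product $(\eta,v)(\eta',v')=(\eta+\eta'\circ\theta_v^0,vv')$. We identify a distribution $u$ on $H$ with $\int u(\eta,v)\E^{\I\langle\eta,x\rangle}\D\eta$ on $\X\rtimes^0G$. This respects convolution and gives $C^*(H)=C^*(\X\rtimes^0G)$. By (P), the fundamental vector fields of $\theta^1$ identify $T^*\X$ with $\X\times\g^*=\h^*$. We orient this space as in \eqref{eq:FH}, and give $\h$ the dual orientation.

\subsection{The volume cocycle}

Let $H$ be any oriented simply connected nilpotent group of dimension $2n$, with positive Haar form $\D h$. Let $y_0,\dots,y_{2n}\in H$, and let $\tau_i\ge0$ be weights with sum $1$.

\begin{lemma}\label{lem:polynomial}
The equation $\sum\tau_i\log(c^{-1}y_i)=0$ has a unique solution $c(\tau)\in H$. It is polynomial in $\tau$, in $y$ and in the structure constants of $\h$.
\end{lemma}

\begin{proof}
By the Baker--Campbell--Hausdorff formula, the equation reads $\log c=\sum\tau_i\log y_i+R$, where $R$ is a finite sum of iterated brackets. Let $\h=\h^1\supset\h^2\supset\cdots$ be the lower central series. Modulo $\h^{l+1}$, the term $R$ depends only on $\log c$ modulo $\h^l$. So iteration stops after at most $2n$ steps and gives the unique solution.
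\end{proof}

Orient the simplex of weights by $\D\tau_1\wedge\dots\wedge\D\tau_{2n}$ and put $\Vol(y_0,\dots,y_{2n})=\int c^*\D h$. This polynomial is left invariant and alternating. By Stokes' theorem it is a homogeneous group cocycle. Such a cocycle defines a cyclic cocycle on the convolution algebra \cite{CM90,PPT15}, here
\[
\varphi_H(f_0,\dots,f_{2n})=\int_{h_0\cdots h_{2n}=1}f_0(h_0)\cdots f_{2n}(h_{2n})\Vol(1,h_1,h_1h_2,\dots,h_1\cdots h_{2n})\,\D h_1\cdots\D h_{2n}
\]
on $\Sch(H)$. For matrices we take the trace of the integrand. The algebra $\Sch(H)$ and the matrix algebras over it are closed under holomorphic functional calculus in their $C^*$-completions \cite{Sch93}. Therefore
\[
\langle H,[e]-[e_\infty]\rangle=(-2\pi\I)^n\frac{(2n)!}{n!}\,\varphi_H(e-e_\infty,\dots,e-e_\infty)
\]
defines a homomorphism $K_0(C^*(H))\to\CC$. It does not depend on the normalization of $\D h$, and it is preserved by orientation preserving isomorphisms of groups.

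If $H$ is Abelian, then $\Vol(1,h_1,h_1h_2,\dots)=\det(h_1,\dots,h_{2n})/(2n)!$. Fourier inversion gives
\[
\int_{\h^*}\widehat f_0\,\D\widehat f_1\wedge\dots\wedge\D\widehat f_{2n}=(2\pi\I)^{2n}(2n)!\,\varphi_H(f_0,\dots,f_{2n}),
\]
and hence
\begin{equation}\label{eq:abelian}
\langle H,[e]-[e_\infty]\rangle=(2\pi\I)^{-n}\int_{\h^*}\tr\bigl(\widehat e\exp(-\D\widehat e\wedge\D\widehat e)\bigr).
\end{equation}

\subsection{The index formula}

\begin{theorem}\label{thm:shubin}
Consider a Shubin action with properties \textup{(P)} and \textup{(R)}, and let $H=\X^*\rtimes G$. Let $\mathbb P\in M_r(\mathbf\Psi^m)$ with $\mathbb P_1$ elliptic. Let $\mathbb Q_0$ be any inverse of $\mathbb P_0$ of order $-m$ modulo Schwartz functions, and put $f=e(\mathbb P_0,\mathbb Q_0)-e_\infty\in M_{2r}(\Sch(H))$. Then
\[
\ind\Op(\mathbb P_1)=(-2\pi\I)^n\frac{(2n)!}{n!}\,\varphi_H(f,\dots,f).
\]
\end{theorem}

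\begin{proof}
The class $\kappa=[e(\mathbb P_0,\mathbb Q_0)]-[e_\infty]\in K_0(C^*(H))$ does not depend on $\mathbb Q_0$, since the possible choices form a convex set. We have to show that the index is $\langle H,\kappa\rangle$.

\textbf{(1)} Let $A=C_0(\X\times[0,1])\rtimes G$. The zoom action trivializes this field over $(0,1]$. So the kernel of the evaluation at $t=0$ is a cone, and this evaluation is invertible in $K$-theory. By (P), the fibre at $t=1$ is the algebra of compact operators on $L^2(\X)$. We obtain a homomorphism
\[
\mathrm{Ind}=\mathrm{ev}_1\circ\mathrm{ev}_0^{-1}\colon K_0(C^*(H))\to\ZZ .
\]

Suppose that $\mathbb A\in\mathbf\Psi^l$ and that $\mathbb A_1$ is a Schwartz function. Let $F$ be the homogeneous function in (S1). Then $F(\cdot,1,\cdot)$ decays rapidly with all derivatives, and
\[
F(x,t,\xi)=t^lF(\beta_{1/t}x,1,\alpha_{1/t}\xi).
\]
So the $\mathbb A_t$ with $0<t\le1$ are bounded in $\Sch(\X\times G)$. As the Fourier transform of $\mathbb A$ is smooth, $t\mapsto\mathbb A_t$ is continuous from $[0,1]$ to $\Sch(\X\times G)$. It therefore defines an element of $A$.

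By (S3), choose $\mathbb Q\in M_r(\mathbf\Psi^{-m})$ such that $\mathbb Q_1$ is a parametrix of $\mathbb P_1$. The last paragraph applies to $1-\mathbb Q*\mathbb P$, to $1-\mathbb P*\mathbb Q$ and to the entries of $e(\mathbb P,\mathbb Q)-e_\infty$. So $[e(\mathbb P,\mathbb Q)]-[e_\infty]$ is a class in $K_0(A)$ that restricts to $\kappa$. Taking the trace at $t=1$ and using Lemma~\ref{lem:calderon}, we get $\mathrm{Ind}(\kappa)=\ind\Op(\mathbb P_1)$.

\textbf{(2)} We construct a class of index one. For $\lambda\in[0,1]$, let the group $G_\lambda=(\g,\cdot_\lambda)$ act on $\X$ by $\theta^t_{\lambda v}$. These action groupoids form a smooth field over the square of parameters $(t,\lambda)$. Over $\lambda>0$ its $C^*$-algebra is the cone $C_0((0,1],A)$. Over $\lambda=0$ it is $C_0(\X\times\g^*\times[0,1])$.

Let $\mathsf b\in K^0(\X\times\g^*)$ be the Bott class, normalized so that the right side of \eqref{eq:abelian} is $1$. Regarded as constant in $t$, it extends uniquely to a class over the square. Denote its fibres by $\mathsf b_{t,\lambda}$. By (P), the edge $t=1$ is Connes' tangent groupoid of $\X$. The associated map $K^0(T^*\X)\to\ZZ$ is the analytic index \cite[Section~II.5]{Con94}. By the index theorem on $\RR^n$ it is given by the right side of \eqref{eq:abelian}, see \cite{ENN96}. Hence $\mathrm{Ind}(\mathsf b_{0,1})=\mathsf b_{1,1}=1$.

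The Connes--Thom isomorphism \cite{Con81} gives $K_0(C^*(H))\cong\ZZ$, because $H$ is simply connected, nilpotent and of even dimension. So $\mathsf b_{0,1}$ is a generator, and $\kappa=\ind\Op(\mathbb P_1)\cdot\mathsf b_{0,1}$.

\textbf{(3)} It remains to prove $\langle H,\mathsf b_{0,1}\rangle=1$. The fibre at $(0,\lambda)$ is $C^*(H_\lambda)$ with $H_\lambda=\X^*\rtimes G_\lambda$. For $\lambda>0$, the map $(\eta,v)\mapsto(\eta,\lambda v)$ is an orientation preserving isomorphism $H_\lambda\to H$, and these maps trivialize the field. So $\langle H_\lambda,\mathsf b_{0,\lambda}\rangle$ does not depend on $\lambda>0$.

The groups $H_\lambda$ have the same underlying space, dilations and Haar measure, and their products depend polynomially on $\lambda$. Fix a homogeneous quasi-norm $|\cdot|$ and put $\|u\|_L=\sup_h(1+|h|)^L|u(h)|$. The quasi-triangle inequality holds uniformly in $\lambda$. So for large $L$ the convolution of $H_\lambda$ satisfies $\|u*u'\|_L\le C\|u\|_L\|u'\|_L$, with $C$ independent of $\lambda$.

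Represent $\mathsf b$ by an idempotent $e$ for $H_0$ that differs from a constant projection by Schwartz functions. With products taken in $H_\lambda$, we have $\|e^2-e\|_L\to0$ as $\lambda\to0$. For small $\lambda$,
\[
e_\lambda=\tfrac12+(e-\tfrac12)\bigl(1+4(e^2-e)\bigr)^{-1/2}
\]
is therefore an idempotent over the unitization of $\Sch(H_\lambda)$, and $\|e_\lambda-e\|_L\to0$. The same power series converges in the $C^*$-algebra of the field over a small interval $[0,\lambda_0]$. Hence $e_\lambda$ represents $\mathsf b_{0,\lambda}$. By Lemma~\ref{lem:polynomial}, the function $\Vol$ of $H_\lambda$ is polynomial in $\lambda$ and in the group variables. For large $L$, dominated convergence gives $\langle H_\lambda,\mathsf b_{0,\lambda}\rangle\to\langle H_0,\mathsf b\rangle$. The limit is $1$ by \eqref{eq:abelian}.
\end{proof}

\begin{corollary}
If the homogeneous dimensions of $G$ and $\X$ have an odd sum, then every elliptic square system of differential operators in the calculus has index zero.
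\end{corollary}

\begin{proof}
The dilation of $H$ by $-1$ is an automorphism, and by assumption it reverses the orientation. So it changes the sign of $\langle H,\cdot\rangle$. We can take for $\mathbb P_0$ a matrix of elements of $\mathfrak U(\h)$ that are homogeneous of degree $m$. The automorphism multiplies it by $(-1)^m$, and so it fixes $\kappa$.
\end{proof}

This applies to the calculus of the representation groupoid of the Heisenberg group of dimension $2d+1$ in \cite{ES24}, where the sum is $3(2d+1)$. That calculus contains a harmonic oscillator, but no elliptic differential system with the index of an annihilation operator.

\section{Applications and comparison to other index theorems}\label{sec:examples}

We return to Theorem~\ref{thm:orbit} and specialize it to real orbits.

\subsection{Nilpotent groups}

\begin{corollary}
Let $\pi$ be an irreducible unitary representation of a simply connected nilpotent group, with orbit $\OO$ of dimension $2n>0$. If $p$ is invertible on the asymptotic cone of $\OO$, then for almost all large $R$
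\[
\ind\pi(P)=-\frac{(n-1)!}{(2\pi\I)^n(2n-1)!}\int_{\OO\cap\{|\xi|=R\}}\tr(p^{-1}\D p)^{2n-1}.
\]
\end{corollary}

\begin{proof}
The orbit is diffeomorphic to $\RR^{2n}$, so $\omega$ is exact. The forms $\tr(p^{-1}\D p)^{2l-1}$ are closed. Hence the terms with $l<n$ in Theorem~\ref{thm:orbit} vanish.
\end{proof}

For the Heisenberg group this is \eqref{eq:FH}, which was not used in Sections~\ref{sec:operators}--\ref{sec:index}.

\subsection{Lie algebra cohomology}

\begin{corollary}\label{cor:cohomology}
Suppose that a real orbit $\OO$ of dimension $2n$ is a Kirillov cycle for $\pi$. Let $\mathfrak q\subset\g_\CC$ be a complex subalgebra of dimension $l\ge1$ on which no element of $C$ vanishes. Then $H^*(\mathfrak q,\HH^\infty)$ is finite dimensional, and
\[
\sum_i(-1)^i\dim H^i(\mathfrak q,\HH^\infty)=(-1)^l\int_{\OO_\nu}\E^{\omega/2\pi},\qquad\OO_\nu=\{\xi\in\OO\mid\xi|_{\mathfrak q}=\nu\}.
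\]
Here $\nu$ is any regular value of the restriction $\OO\to\mathfrak q^*$, and $\OO_\nu$ is cooriented by the complex orientation of $\mathfrak q^*$.
\end{corollary}

\begin{proof}
Fix a Hermitian metric on $\mathfrak q$. Let $\partial$ be the Chevalley--Eilenberg differential on $\HH^\infty\otimes\bigwedge\mathfrak q^*$, and let $D=\partial+\partial^*$ with the formal adjoint. The operator $D^2$ has the scalar principal symbol $\bigl|\xi|_{\mathfrak q}\bigr|^2$, which is positive on $C$. By Theorem~\ref{thm:orbit}, $D$ has finite index and $2\ind D=\ind D^2=0$. The kernel and the range of $D$ are orthogonal, so they are complementary. This Hodge decomposition identifies the cohomology with $\ker D$. It also identifies the Euler characteristic with the index of $D$ from even to odd degrees.

The symbol of the latter operator is the pull-back of the Koszul symbol on $\mathfrak q^*\cong\CC^l$. In our normalization, the Chern character of the Koszul symbol is $(-2\pi\I)^l$ times the class in $H_c^{2l}(\CC^l)$ dual to a point. The map $\OO\to\mathfrak q^*$ is proper by the assumption on $C$. The first formula of Theorem~\ref{thm:orbit} now gives the claim.
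\end{proof}

\subsection{Semisimple groups}

\begin{example}
For $G=\mathrm{SL}_2(\RR)$, the orbit of a discrete series representation is one sheet of a hyperboloid. Then $\partial\Gamma_R$ is a circle, and the index is minus a winding number, as for Toeplitz operators. For a regular unitary principal series representation the orbit is a one-sheeted hyperboloid. Then $\partial\Gamma_R$ consists of two circles, and we obtain the difference of two winding numbers, as for pseudodifferential operators on $S^1$.
\end{example}

\begin{example}
Let $\pi$ be a discrete series representation of a connected linear semisimple group, with orbit $\OO=G\cdot\lambda$ and $\lambda\in\mathfrak k^*$. Here $\g=\mathfrak k\oplus\mathfrak p$ is a Cartan decomposition. Parthasarathy's Dirac operator has as its symbol the Clifford multiplication by $\xi|_{\mathfrak p}$. The cone $C$ consists of nilpotent elements and so does not meet $\mathfrak k^*$. Hence the operator is $\pi$-elliptic.

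As in Corollary~\ref{cor:cohomology}, its index between the half-spin modules is, up to sign, the Liouville volume of $\OO\cap\mathfrak k^*=K\cdot\lambda$. This is the dimension of the representation of $\mathfrak k$ with infinitesimal character $\lambda$, in agreement with \cite{Par72}. The example shows that the terms containing $\omega$ in \eqref{eq:intro-orbit} cannot be omitted.
\end{example}

\end{document}
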